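\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\PSH}{\mathrm{PSH}}

\title{Perron's Method and the BDPP Conjecture on Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McCleerey showed that the BDPP conjecture holds on a compact K\"ahler manifold if some modification of it carries a plurisupported current in a K\"ahler class, and Tosatti has since removed this hypothesis. We give a short proof which also needs no such hypothesis. The required positive current is obtained from an infimum of piecewise smooth supersolutions, and its mass is bounded below by Bedford--Taylor theory. We do not use the Calabi--Yau theorem, the Hahn--Banach theorem, or the regularity theory of envelopes.
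\end{abstract}

\maketitle

\section{Introduction}

Let $X^n$ be a connected compact K\"ahler manifold. A basic problem is to produce a closed positive current in a difference of classes $[\alpha-\beta]$, knowing only intersection numbers. When $[\beta]$ contains a divisor, one can look for a current in $[\alpha]$ which is singular along the divisor, and then subtract. In general there are no divisors to subtract, and this was long the obstacle to the conjecture of Boucksom--Demailly--P\u aun--Peternell \cite{BDPP}. The conjecture has several standard formulations, so we fix our terminology to include each of them.

\begin{defn}\label{BDPP}
We say that the {\bf BDPP conjecture holds on $X$} if:
\begin{enumerate}[(1)]
\item $\vol(\alpha-\beta)\geq\int_X\alpha^n-n\int_X\alpha^{n-1}\wedge\beta$ for all nef classes $[\alpha],[\beta]$;
\item $\vol$ is $C^1$ on the big cone, with differential $n\langle\alpha^{n-1}\rangle$ at $[\alpha]$;
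\item $\vol(\alpha)=\langle\alpha^{n-1}\rangle\cdot\alpha$ for every big class $[\alpha]$;
\item the pseudoeffective cone $\mathcal E$ and the movable cone $\mathcal M$ are dual.
\end{enumerate}
\end{defn}

Our goal is a simple proof of the following theorem. A closed positive $(1,1)$-current is called \emph{plurisupported} if it is carried by a pluripolar set.

\begin{thm}[McCleerey {\cite[Thm.~1.6]{Mc}}]\label{Mc}
The BDPP conjecture holds on a compact K\"ahler manifold $Y$ whenever there is a proper modification $X\to Y$ such that some K\"ahler class on $X$ contains a plurisupported current.
\end{thm}

In \cite{Mc} the conclusion is referred to as \cite[Conj.~10.1]{BDPP}. What is proved there is (3), which gives the other three statements by Boucksom's appendix to \cite{WN}. Statement (1) is part (ii) of \cite[Conj.~10.1]{BDPP}. Part (i), on Morse integrals of arbitrary smooth forms, is a stronger problem which is treated neither in \cite{Mc} nor here; see \cite{LMMQ}.

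Our argument never needs the plurisupported current. It therefore proves Theorem \ref{Mc} in the more general form recently obtained by Tosatti \cite{To}:

\begin{thm}\label{main_intro}
(Theorem \ref{main}) The BDPP conjecture holds on every compact K\"ahler manifold.
\end{thm}

Popovici \cite{Po}, refining work of Chiose and Xiao, showed that $[\alpha-\beta]$ is big when the right-hand side of (1) is positive. Witt Nystr\"om \cite{WN} settled the projective case, by letting envelopes become singular along an ample divisor and estimating their mass on contact sets. McCleerey replaced the divisor by a plurisupported current, using a subtraction theorem for such currents and a bound for the pluripolar mass of envelopes. Tosatti uses instead a current in $[\beta]$ supported on a Lebesgue null set. He regularizes it, solves a sequence of Calabi--Yau equations for each Gauduchon metric, proves that mass concentrates in the limit, and concludes by Hahn--Banach separation in the space of currents. In all three papers, one then reaches (3) by applying a Morse-type inequality on a sequence of approximate Zariski decompositions.

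None of these constructions of singular currents is needed below. We prove the following inequality directly for big classes, after which (1)--(4) take a few lines each, on $X$ itself.

\begin{thm}\label{morse_intro}
(Theorem \ref{morse}) If $[\alpha]$ is big and $\beta$ is a K\"ahler form, then:
\[
\vol(\alpha-\beta)\geq\vol(\alpha)-n\langle\alpha^{n-1}\rangle\cdot\beta.
\]
\end{thm}

Write $\theta=\alpha-\beta$, and let $M$ be the right-hand side. The idea is to approach a $\theta$-psh function from above, through piecewise smooth functions $f\leq0$ which \emph{fail} to be $\theta$-psh wherever they are negative. We call these barriers. Perron's argument shows that their infimum is $\theta$-psh or identically $-\infty$. On the other hand, comparing a barrier with its $\alpha$-psh envelope shows that $\{f=0\}\cap\{\theta>0\}$ has $\theta^n$-mass at least $M$. This measure does not depend on $f$, so the bound passes to the infimum by compactness.

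Several ingredients are borrowed. Estimating envelopes on their contact sets is the method of \cite{WN}. Proposition \ref{perron} is Perron's method as used in viscosity theory \cite{Is}. Lower envelopes of supersolutions, and psh envelopes of supersolutions, were studied for Monge--Amp\`ere equations by Guedj--Lu--Zeriahi \cite{GLZ}. Lemma \ref{contact} is a weak form of the contact formula of Berman \cite{Be} and Di Nezza--Trapani \cite{DT}, which we prove directly. Lemma \ref{algebra} is the usual eigenvalue inequality of the subject (cf.\ \cite[\S10]{BDPP}). The deductions in subsection \ref{subsect_BDPP} are variants of those in \cite{BDPP,BFJ} and the appendix to \cite{WN}; see also Xiao \cite{Xi} for Morse-type inequalities with $[\alpha]$ big. What is new, to our knowledge, is the mass bound for barriers (Proposition \ref{mass}) and its combination with Perron's method.

Section 2 introduces barriers and studies their infimum. Section 3 proves the mass bound, and then Theorems \ref{morse_intro} and \ref{main_intro}.

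\medskip

We close the introduction with our notation and the background results we quote. The letters $\alpha,\beta,\theta,\sigma$ denote smooth, closed, real $(1,1)$-forms, and $\alpha_u:=\alpha+\ddbar u$. For $f$ continuous, we set:
\[
P_\alpha(f):=\big(\sup\{u\in\PSH(X,\alpha)\ |\ u\leq f\}\big)^*,\qquad V_\alpha:=P_\alpha(0).
\]
If $[\alpha]$ is pseudoeffective, then $P_\alpha(f)\leq f$ is $\alpha$-psh with minimal singularities. The volume is homogeneous of degree $n$, positive on big classes, and zero on all other classes. The cone $\mathcal M\subset H^{n-1,n-1}(X,\R)$ is the closed convex cone generated by the classes $\mu_*[\omega_1\wedge\dots\wedge\omega_{n-1}]$, where $\mu:\widetilde X\to X$ is a modification and the $\omega_j$ are K\"ahler forms on $\widetilde X$.

Apart from elementary properties of psh functions, we use only the following standard facts.

\begin{enumerate}[(A)]
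\item The currents $(\ddbar v)^k$ converge weakly along decreasing sequences of psh functions with locally bounded limit. If $v\leq w$ are locally bounded psh functions, then $(\ddbar v)^n\leq(\ddbar w)^n$ as measures on $\{v=w\}$. See \cite{BT} and \cite[Ch.~3]{GZ}.

\item Let $[\alpha]$ be big. Its ample locus $\Omega_\alpha$ is the complement of a proper analytic set. Any $u\in\PSH(X,\alpha)$ with minimal singularities is locally bounded on $\Omega_\alpha$, and for every $\beta$:
\[
\int_{\Omega_\alpha}\alpha_u^n=\vol(\alpha),\qquad \int_{\Omega_\alpha}\alpha_u^{n-1}\wedge\beta=\langle\alpha^{n-1}\rangle\cdot\beta.
\]
If $v\in\PSH(X,\alpha)$ is locally bounded off a proper analytic set $Z$, then $\int_{X\setminus Z}\alpha_v^n\leq\vol(\alpha)$. The class $\langle\alpha^{n-1}\rangle$ lies in $\mathcal M$ and is continuous on the big cone. See \cite[\S1]{BEGZ} and \cite[\S3]{BDPP}.

\item If $[\alpha]$ is big, $f$ is continuous, and $u=P_\alpha(f)$, then $\alpha_u^n=0$ on $\Omega_\alpha\cap\{u<f\}$. This is balayage; see \cite[\S9]{BT} or \cite[Lemma~2.7]{DL}.
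\end{enumerate}


\section{Barriers}

In this section we fix a form $\theta$, with no positivity assumption on its class, and construct a candidate for a $\theta$-psh function.

\begin{defn}\label{barrier}
A {\bf barrier} for $\theta$ is a function of the form:
\[
f=\min\{q_0,q_1,\dots,q_m\},\qquad m\geq 0,\quad q_0=0,\quad q_j\in C^\infty(X),
\]
such that, for each $j\geq1$, the form $\theta_{q_j}$ has a negative eigenvalue at every point of $\{f=q_j\}$. We write $F$ for the pointwise infimum of all barriers.
\end{defn}

Barriers are continuous and $0$ is a barrier, so $F:X\to[-\infty,0]$ is upper semicontinuous. The minimum of two barriers $f,g$ is a barrier: if $q_j$ is one of the functions defining $f$, then $\{\min\{f,g\}=q_j\}\subseteq\{f=q_j\}$, and likewise for $g$. Consequently, for $q$ continuous and $K\subseteq X$ compact:
\begin{equation}\label{dini}
F<q\text{ on }K\quad\Longrightarrow\quad f<q\text{ on }K\text{ for some barrier }f.
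\end{equation}
Indeed, finitely many of the open sets $\{f<q\}$ cover $K$, and we take the minimum of the corresponding barriers.

\begin{prop}\label{perron}
Either $F\equiv-\infty$ or $F\in\PSH(X,\theta)$.
\end{prop}

\begin{proof}
Write $\theta=\ddbar\rho$ in a chart. We must show that $v:=F+\rho$ satisfies the sub-mean value inequality on closed affine discs in the chart. Suppose this fails. After an affine change of the coordinates $z=(z_1,z')$, the chart contains the closure of the unit polydisc $\Delta$, and:
\[
v(0)>\frac1{2\pi}\int_0^{2\pi}v(e^{it},0)\,dt.
\]
As $v$ is upper semicontinuous, there is a harmonic polynomial $h(z_1)$ with $h>v(\cdot,0)$ on the unit circle and $h(0)<v(0)$. Fix $0<\e<v(0)-h(0)$ and set:
\[
q:=h(z_1)+\e(1-|z_1|^2)+C|z'|^2-\rho.
\]
Then $q(0)<F(0)$, and $\theta_q$ is negative in the $z_1$-direction. The open sets $\{q>F\}$ increase with $C$ and together cover $\partial\Delta$, so we can fix $C$ such that $q>F$ on $\partial\Delta$.

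Choose a smooth cut-off $0\leq\tau\leq1$, equal to $1$ on $\overline\Delta$ and compactly supported in the open set $\Delta\cup\{q>F\}$. Replace $q$ by $\tau q+(1-\tau)\in C^\infty(X)$. This does not change $q$ on $\Delta$, and since $F\leq0$, we now have $q>F$ on $X\setminus\Delta$. By \eqref{dini}, some barrier $f$ satisfies $f<q$ on $X\setminus\Delta$. Thus $\min\{f,q\}$ can equal $q$ only in $\Delta$, where $\theta_q$ has a negative eigenvalue, and so it is a barrier. This gives $F(0)\leq q(0)$, a contradiction.
\end{proof}


\section{Estimate on the Contact Mass of Envelopes}

We now show that the zero set of a barrier cannot be small. This excludes the first alternative in Proposition \ref{perron} and gives the volume bound at the same time.

\subsection{Contact Mass Inequality}

We need two lemmas, one local and one pointwise.

\begin{lem}\label{contact}
Let $\beta$ be a K\"ahler form, and let $u$ be a locally bounded $\sigma$-psh function on an open set $\Omega\subseteq X$. Suppose that $u\leq q$ with $q$ smooth, and put $E:=\Omega\cap\{u=q\}$. Then $\sigma_q\geq0$ at each point of $E$, and as measures on $E$:
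\[
\sigma_u^n=\sigma_q^n,\qquad \sigma_u^{n-1}\wedge\beta\geq\sigma_q^{n-1}\wedge\beta.
\]
\end{lem}

\begin{proof}
Replacing $(\sigma,u)$ by $(\sigma_q,u-q)$, we may assume $q=0$. We may also assume that $\Omega$ is a coordinate ball on which $\sigma=\ddbar\rho$. At a point $x\in E$, the smooth function $\rho$ touches the psh function $\rho+u$ from above. It therefore satisfies the sub-mean value inequality on discs centered at $x$, so $\sigma(x)\geq0$. Hence, for $\e>0$, both $u$ and $0$ are $(\sigma+\e\beta)$-psh near $E$, and (A) gives:
\[
\sigma_u^n\leq(\sigma_u+\e\beta)^n\leq(\sigma+\e\beta)^n\quad\text{on }E.
\]
Thus $\sigma_u^n\leq\sigma^n$ on $E$. It remains to show that $\sigma_u^k\wedge\beta^{n-k}\geq\sigma^k\wedge\beta^{n-k}$ on $E$ for $k=n-1,n$.

Let $x\in E$ be a Lebesgue density point of $E$, and put $w_r(y):=r^{-2}u(x+ry)$ for $|y|<2$ and small $r>0$. For some $C$ independent of $r$, the functions $w_r+C|y|^2$ are psh, are at most $4C$, and vanish at $0$. They are therefore relatively compact in $L^1_{\rm loc}$. Since $x$ is a density point of $\{u=0\}$, we have $w_r\to0$ in measure as $r\to 0$, and hence in $L^1_{\rm loc}$. If $\kappa_r=r^{-2n}\kappa(\cdot/r)$ is a standard radial mollifier, it follows that:
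\[
\frac{\partial^2(u*\kappa_r)}{\partial z_a\partial\bar z_b}(x)=\int_{|y|\leq1}w_r\,\frac{\partial^2\kappa}{\partial y_a\partial\bar y_b}\,dV(y)\longrightarrow0.
\]
So the semipositive forms $S_r:=\ddbar\big((\rho+u)*\kappa_r\big)$ converge to $\sigma$ almost everywhere on $E$, while their potentials decrease to $\rho+u$. For any compact $K\subseteq E$, Fatou's lemma and the weak convergence in (A) now give:
\[
\int_K\sigma^k\wedge\beta^{n-k}\leq\liminf_{r\to0}\int_KS_r^k\wedge\beta^{n-k}\leq\int_K\sigma_u^k\wedge\beta^{n-k}.\qedhere
\]
\end{proof}

For a real $(1,1)$-form $\gamma$, we let $\gamma_+^n$ equal $\gamma^n$ where $\gamma$ is positive definite, and $0$ elsewhere.

\begin{lem}\label{algebra}
If $\gamma\geq0$ and $\beta>0$ at a point, then $\gamma^n-n\gamma^{n-1}\wedge\beta\leq(\gamma-\beta)^n_+$ there.
\end{lem}

\begin{proof}
Let $0\leq a_1\leq\dots\leq a_n$ be the eigenvalues of $\gamma$ with respect to $\beta$. The left-hand side, divided by $\beta^n$, is $\prod_ja_j-\sum_j\prod_{l\neq j}a_l$. If $a_1\leq1$, this is at most $(a_1-1)a_2\cdots a_n\leq0$. If $a_1>1$, it equals:
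\[
\Big(1-\sum_j\frac1{a_j}\Big)\prod_ja_j\leq\prod_j\Big(1-\frac1{a_j}\Big)\prod_ja_j=\prod_j(a_j-1).\qedhere
\]
\end{proof}

\begin{prop}\label{mass}
Suppose that $[\alpha]$ is big, $\beta$ is a K\"ahler form, and $f$ is a barrier for $\theta:=\alpha-\beta$. Then:
\[
\int_{\{f=0\}}\theta_+^n\geq\vol(\alpha)-n\langle\alpha^{n-1}\rangle\cdot\beta.
\]
\end{prop}

\begin{proof}
Write $f=\min\{q_0,\dots,q_m\}$ as in Definition \ref{barrier}, and let $u:=P_\alpha(f)$, so that $u\leq q_j$ for all $j$. By (C), the measure $\alpha_u^n$ on $\Omega_\alpha$ is carried by $\Omega_\alpha\cap\{u=f\}$. Partition this set into Borel sets $E_0,\dots,E_m$ such that $u=f=q_j$ on $E_j$. Using (B), then Lemma \ref{contact} and the positivity of $\alpha_u^{n-1}\wedge\beta$, and then Lemma \ref{algebra}, we get:
\begin{align*}
\vol(\alpha)-n\langle\alpha^{n-1}\rangle\cdot\beta
&=\int_{\Omega_\alpha}\alpha_u^n-n\int_{\Omega_\alpha}\alpha_u^{n-1}\wedge\beta\\
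&\leq\sum_{j=0}^m\int_{E_j}\big(\alpha_{q_j}^n-n\alpha_{q_j}^{n-1}\wedge\beta\big)
\leq\sum_{j=0}^m\int_{E_j}(\theta_{q_j})_+^n.
\end{align*}
The terms with $j\geq1$ in the last sum vanish, because $\theta_{q_j}$ has a negative eigenvalue at each point of $E_j$. Since $q_0=0$ and $E_0\subseteq\{f=0\}$, we are done.
\end{proof}

\subsection{The Morse Inequality}

Next we pass from a single barrier to the infimum $F$.

\begin{thm}\label{morse}
If $[\alpha]$ is big and $\beta$ is a K\"ahler form, then:
\[
\vol(\alpha-\beta)\geq M:=\vol(\alpha)-n\langle\alpha^{n-1}\rangle\cdot\beta.
\]
\end{thm}

\begin{proof}
We may assume $M>0$. Let $F$ be the infimum of the barriers for $\theta:=\alpha-\beta$, and let $D$ be the compact set $\{F=0\}$. If $U\supseteq D$ is open, then $F<0$ on $X\setminus U$, so by \eqref{dini} there is a barrier $f$ with $\{f=0\}\subseteq U$. Proposition \ref{mass} gives $\int_U\theta_+^n\geq M$. By outer regularity:
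\[
\int_D\theta_+^n\geq M>0.
\]
In particular $D\neq\emptyset$, so $F\in\PSH(X,\theta)$ by Proposition \ref{perron}, and $[\theta]$ is pseudoeffective. The same argument applies with $(1+\e)\beta$ in place of $\beta$ for small $\e>0$, so $[\theta]$ is big.

Finally, $F\leq V_\theta\leq0$, so $V_\theta=0$ on $D$. Apply (B), and Lemma \ref{contact} with $u=V_\theta$ and $q=0$. Since $X\setminus\Omega_\theta$ has Lebesgue measure zero, we obtain:
\[
\vol(\theta)\geq\int_{D\cap\Omega_\theta}\theta_{V_\theta}^n=\int_D\theta_+^n\geq M.\qedhere
\]
\end{proof}

\subsection{The BDPP Conjecture}\label{subsect_BDPP}

It remains to deduce the four statements of Definition \ref{BDPP}. Theorem \ref{Mc} follows by applying the next result to $Y$.

\begin{thm}\label{main}
The BDPP conjecture holds on every compact K\"ahler manifold $(X,\omega)$.
\end{thm}

\begin{proof}
(1) If $[\alpha]$ and $[\beta]$ are nef, apply Theorem \ref{morse} to K\"ahler forms in $[\alpha+\e\omega]$ and $[\beta+\e\omega]$. For a K\"ahler class, the products in (B) are the usual intersection products. The difference of the two classes does not depend on $\e$, so we can let $\e\to0$.

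(2) Let $[\alpha]$ be big, $\beta$ a K\"ahler form, and $t>0$. Then:
\[
n\langle\alpha^{n-1}\rangle\cdot\beta\leq\frac{\vol(\alpha+t\beta)-\vol(\alpha)}{t}\leq n\langle(\alpha+t\beta)^{n-1}\rangle\cdot\beta.
\]
The second inequality is Theorem \ref{morse} for the pair $(\alpha+t\beta,t\beta)$. The first follows by expanding the bound $\int_{\Omega_\alpha}(\alpha_{V_\alpha}+t\beta)^n\leq\vol(\alpha+t\beta)$ from (B). For small $t$, both inequalities also hold with $\alpha-t\beta$ in place of $\alpha$. As $\langle\alpha^{n-1}\rangle$ is continuous, $\vol$ has the continuous partial derivative $n\langle\alpha^{n-1}\rangle\cdot\beta$ in the direction $[\beta]$. This proves (2), because $H^{1,1}(X,\R)$ has a basis of K\"ahler classes.

(3) Differentiate $\vol(t\alpha)=t^n\vol(\alpha)$ at $t=1$, using (2).

(4) Closed positive $(1,1)$-currents pull back under modifications, so $\mathcal E$ pairs non-negatively with $\mathcal M$. Conversely, suppose that $[\alpha]$ pairs non-negatively with $\mathcal M$. Take any $t>0$ such that the class of $\sigma:=\alpha+t\omega$ is big; all large $t$ have this property. Since $\langle\sigma^{n-1}\rangle\in\mathcal M$, (3) gives:
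\[
\vol(\sigma)=\langle\sigma^{n-1}\rangle\cdot(\alpha+t\omega)\geq t\,\langle\sigma^{n-1}\rangle\cdot\omega.
\]
By Theorem \ref{morse}, $\vol(\sigma-\frac t{2n}\omega)\geq\frac12\vol(\sigma)>0$. Thus $[\alpha+(1-\frac1{2n})t\omega]$ is big as well. Iterating shows that $[\alpha]$ is a limit of big classes, so $[\alpha]\in\mathcal E$. Hence $\mathcal E$ is the dual of $\mathcal M$. As $\mathcal M$ is a closed convex cone, it is in turn the dual of $\mathcal E$.
\end{proof}


\end{document}
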